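# Birational cancellation in the Sarkisov Program

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m$, I attach a stably rational complex variety $X(C)$ to each Galois cover $C\to\mathbb P^1$ with a suitable group and large genus. I show that the birational type of $X(C)\times Y$ determines both $C$ and the birational type of $X(C)$, for every rationally connected $Y$ of dimension at most $m$. The same holds for twisted products, and none of these varieties is birational to a Fano variety with canonical singularities. Thus every stable birational class of rationally connected varieties contains continuous moduli that survive multiplication by $\mathbb P^m$. The proof shows that a certain torus acts on one step of every tower of Mori fibre spaces.

## 1. Introduction

Let $Z$ be a nonsingular rationally connected projective variety over $\mathbb C$. The Minimal Model Program (MMP) replaces $Z$ by a Mori fibre space, and it can then be run again on the base. This presents $\mathbb C(Z)$ as a *Mori tower*: a chain of function fields of terminal Fano varieties of Picard rank one, each defined over the next field in the chain. The tower is far from unique. Its top steps are compared by the following theorem.

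**Theorem 1.1** [HM13]. *Any birational map between Mori fibre spaces factors into finitely many Sarkisov links.*

Kaloghiros [Kal13] described the relations among these links, and Blanc, Lamy and Zimmermann [BLZ21] used them to construct quotients of Cremona groups. The original purpose of the Sarkisov Program, however, is to tell birational types apart. It is most effective when there are few links. A product $X\times\mathbb P^m$ has a great many, and some birational information is lost in it.

**Theorem 1.2** [BCSS85, SB04]. *There is an irrational threefold $X$ such that $X\times\mathbb P^2$ is rational.*

Recently, Gong and Xu [GX26] proved that $X\times\mathbb P^1$ is irrational for every smooth cubic threefold $X$, although some of these are stably rational. Methods based on a blowup formula meet an obstacle at $m=2$, where $X$ itself becomes a possible centre in $X\times \mathbb P^m$.

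This paper asks how much of $X$ can be recovered from $X\times\mathbb P^m$ when all stable invariants vanish. Let $G$ be a finite group, $M$ a $G$-lattice of rank $n$, and $C\to\mathbb P^1$ a connected Galois cover with group $G$. Let $T$ be the torus over $k=\mathbb C(\mathbb P^1)$ that has character lattice $M$ and is split by $\mathbb C(C)$. Denote by $X(C)$ a nonsingular projective complex variety with function field $k(T)$. An *$m$-extension* of $X(C)$ is a variety $Z$ with a dominant rational map to $X(C)$ whose general fibre is rationally connected of dimension at most $m$.

**Theorem 1.3.** *For every $m\geq1$ there are $G$, $M$ and $g_0$ such that the following holds for all $G$-covers of genus at least $g_0$.*

1. *$X(C)$ is stably rational.*
2. *If an $m$-extension of $X(C_1)$ is birational to an $m$-extension of $X(C_2)$, then $C_1\simeq C_2$ compatibly with the maps to $\mathbb P^1$, and $X(C_1)$ is birational to $X(C_2)$.*
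3. *No $m$-extension of $X(C)$ is birational to a Fano variety with canonical singularities.*

This rests on a rigidity statement for towers.

**Theorem 1.4.** *In this setting, every Mori tower of an $m$-extension of $X(C)$ has a step that is defined over a field containing $k$ and on which $T$ acts faithfully.*

**Corollary 1.5.** *Let $Y$ be rationally connected and let $m\geq 0$. There are continuum many varieties $Y_i$ of the same dimension, all stably birational to $Y$, such that the $Y_i\times\mathbb P^m$ are pairwise non-birational and irrational.*

In particular, the number of variables needed to make a stably rational variety rational is unbounded. In my examples the dimension grows with $m$. I do not know whether that number is bounded in each fixed dimension.

### Outline

The lattice $M$ is a stably free ideal in a definite quaternion order, of the kind studied by Swan [Swa62]. It is chosen to have large *width*: every nonzero character pairs to a large number with some Galois conjugate of any nonzero cocharacter. Section 2 constructs $M$ and recalls the results of Birkar that I use.

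Section 3 shows that the anticanonical weight polytope of a Fano variety with a $T$-action is bounded in terms of $m$ alone, so it is very small compared with $M$. This forces the action to extend to extractions, and to lift to Fano fibrations of small relative dimension. The use of isogenies and multiplier ideals there is modelled on the study of theta divisors in [EL97].

In Section 4, I follow the torus through a chain of links. The large genus of $C$ plays the role that a large discriminant plays in Sarkisov's theorem on conic bundles [Sar80].

## 2. Preliminary Results

### 2.1. Lattices and tori

**Set up 2.1.** Let $h=2^a\ell$, where $a\geq2$ and $\ell$ is an odd prime. Let $\zeta$ be a primitive $h$-th root of unity, and set
$$\Lambda=\mathbb Z[\zeta]\oplus\mathbb Z[\zeta]\iota,\qquad \iota^2=-1,\quad \iota\zeta=\zeta^{-1}\iota .$$
This is an order in a totally definite quaternion algebra over $E=\mathbb Q(\zeta+\zeta^{-1})$. Since $\mathbb Q(\zeta)/E$ is unramified at all finite primes, $\Lambda$ is maximal and has trivial discriminant.

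Let $G=\langle\zeta,\iota\rangle$, a group of order $2h$. Let $M$ be a nonzero left ideal of $\Lambda$, of rank $n$, and let $N$ be its dual lattice. Then $M_{\mathbb Q}$ is irreducible, $-1\in G$, and an element of $G$ of order $d$ has minimal polynomial $\Phi_d$ on $M$.

For $0\neq\rho\in N$, define a $G$-invariant norm on $M_{\mathbb R}$ by
$$\|u\|_\rho=\max_{g\in G}|\langle gu,\rho\rangle| .$$
The *width* $w(M)$ is the minimum of $\|u\|_\rho$ over all nonzero $u\in M$ and $\rho\in N$.

**Lemma 2.2.** *Given $w\geq1$, for all large $h$ there is a stably free $M$ with $w(M)>w$.*

*Proof.* Let $f=[E:\mathbb Q]$, so that $|G|\leq12f$. The root discriminant of $E$ is at least $h/4$.

By Eichler's formula, the mass of $\Lambda$ is $2^{1-f}|\zeta_E(-1)|h_E$. The stable isomorphism classes of ideals are indexed by the narrow class group of $E$, and they all have the same mass [Vig76, SV19]. The number of isomorphism classes of stably free ideals is therefore at least
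$$4^{-f}|\zeta_E(-1)|\geq\big((h/4)^{3/2}/8\pi^2\big)^f .$$

Suppose that $\|u\|_\rho\leq w$ for nonzero $u$ and $\rho$. The map $x\mapsto\sum_g\langle g^{-1}x,\rho\rangle g$ embeds $M$ in the isotypic part of $\mathbb Z[G]$, which in turn embeds in $\Lambda$. The image $z$ of $u$ in $\mathbb Z[G]$ has coefficients bounded by $w$, so there are at most $(2w+1)^{12f}$ possibilities for it. By Parseval's identity and the inequality of the means, the ideal $\mathfrak n=(\operatorname{nrd}z)$ has norm at most $(6hw^2)^f$.

Now $M$ is isomorphic to an integral ideal containing $z$, and the reduced norm of such an ideal divides $\mathfrak n$. There are $\sum_{\mathfrak c\mid\mathfrak d}\mathrm N\mathfrak c$ integral left ideals of reduced norm $\mathfrak d$. So for each $z$ the number of possibilities is at most
$$\mathrm N\mathfrak n\prod_{\mathfrak p\mid\mathfrak n}(1-1/\mathrm N\mathfrak p)^{-2}\leq4^{6f}(\mathrm N\mathfrak n)^{5/4}.$$
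Here I used that at most $6f$ primes have norm less than $16$. Hence at most $(c(w)h^{5/4})^f$ classes have width at most $w$. For large $h$ this is less than the number of stably free classes. ∎

**Lemma 2.3.** *If $M$ is stably free, then $T$ is stably rational over $k$.*

*Proof.* The lattice $\Lambda$ is induced from the cyclic subgroup of order $2\ell$. The inducing lattice is $I_2\otimes I_\ell$, the product of the augmentation ideals of $C_2$ and $C_\ell$. There is an exact sequence
$$0\to I_2\otimes I_\ell\to\mathbb Z[C_2\times C_\ell]\oplus\mathbb Z\to\mathbb Z[C_2]\oplus\mathbb Z[C_\ell]\to0,$$
where $1\in\mathbb Z$ maps to an invariant pair whose augmentations differ by $1$. So the torus $T_\Lambda$ is a quotient of one quasi-trivial torus by another, and is stably rational [Vos98]. Finally, $T\times T_\Lambda^i\simeq T_\Lambda^{i+1}$ for some $i$. ∎

### 2.2. Varieties of Fano type

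Varieties are normal, projective and geometrically integral, unless stated otherwise. Ground fields are finitely generated over $\mathbb C$, or are algebraic closures of such fields. The results of [BCHM10] apply over them by spreading out. The letter $A$ denotes log discrepancy.

**Definition 2.4.** A variety $W$ is *of type $\delta$* if it has a big $\mathbb Q$-boundary $\Delta$ such that $(W,\Delta)$ is $\delta$-lc and $K_W+\Delta\sim_{\mathbb Q}0$.

This property passes to birational contractions, to terminalisations, and to generic fibres of contractions. A $\mathbb Q$-factorial variety of type $\delta$ is a Mori dream space. I use the following results.

**(A) Boundedness** [Bir21]. Varieties of type $\delta$ and dimension at most $m$ are geometrically bounded.

Let $F$ be such a variety which is Fano, with boundary $\Delta$. Then there are $r$ and $\tau>0$, depending only on $m$ and $\delta$, with two properties. First, $-rK_F$ is very ample, and its section ring is generated in degree one with relations of bounded degree. Second, $(F,\Delta+\tau D)$ is $\delta/2$-lc for every effective $D\sim_{\mathbb Q}-K_F$.

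**(B) The canonical bundle formula** [Kol07]. Let $W\to B$ be a contraction and let $K_W+\Delta\sim_{\mathbb Q}0$ over $B$, where $\Delta$ is effective and klt on the generic fibre. For a divisor $p$ over $B$, let $\operatorname{lct}_p$ be the minimum of $A_{W,\Delta}(E)/\mu_E$ over the divisors $E$ that restrict to $\mu_E\operatorname{ord}_p$. On a sufficiently high model $B'$ of $B$, the divisor $K_W+\Delta$ is a pullback of
$$K_{B'}+\sum_p(1-\operatorname{lct}_p)\,p+(\text{a nef divisor}).$$

**(C) Singularities of the base** [Bir23, Theorem 1.1]. If $W$ is of type $\delta$ and $W\to B$ is a contraction, then $B$ is of type $\delta'$. Here $\delta'>0$ depends only on $\delta$ and on $\dim W-\dim B$. (Since $\Delta$ is big, the generalised pair of [Bir23] can be perturbed to an ordinary one.)

**(D) Generic generation** [DM19, Theorem A]. Let $(U,\Gamma)$ be lc and let $\pi\colon U\to\mathbb P^n$ be surjective. Let $P\sim_{\mathbb Q}b(K_U+\Gamma)$ be Cartier, with $b$ a positive integer. Then $\pi_*\mathcal O(P)\otimes\mathcal O(b(n^2+1))$ is generically generated by global sections.

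**(E) Links** [BLZ21, Theorem 4.28 and Corollary 3.6]. Each link in Theorem 1.1, say from $Y_1/B_1$ to $Y_2/B_2$, comes from a contraction $W\to R$. The $Y_i$ are birational contractions of $W$ over $R$, and the $B_i$ map to $R$. The generic fibre of $W\to R$ is terminal, $\mathbb Q$-factorial and of type $1/2$.

**Lemma 2.5.** *For each $m$ there are $\varepsilon>0$ and $c$ with the following property. Let $(Z,\Delta)$ be a klt pair of dimension at most $m$ over a field $k'$, with $\Delta$ big and $K_Z+\Delta\sim_{\mathbb Q}0$. Then a geometric divisor over $Z$ of log discrepancy less than $\varepsilon$ has at most $c$ Galois conjugates.*

*Proof.* I use induction on $m$. Let $E$ be the corresponding divisor over $k'$. I must bound the degree of the algebraic closure of $k'$ in the residue field of $E$. After extractions, $Z$ is terminal and $\mathbb Q$-factorial and contains $E$.

Let $i=\lfloor1/\varepsilon\rfloor$ and run a $-(K_Z+(1-1/i)E)$-MMP. By [Bir19, Theorem 1.7], there is an lc $r$-complement $\Delta^+\geq(1-1/i)E$ on $Z$, with $r=r(m)$. If $i>r$, then $E$ has coefficient $1$ in $\Delta^+$. A general member of the relevant linear system has the same properties, so we may take $\Delta^+$ over $k'$.

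Now run a $K_Z$-MMP, ending with a Mori fibre space over $Z_1$ with generic fibre $F$. The pair $(F,\Delta^+_F)$ belongs to a bounded family. Let $\nu$ be the restriction of $E$ to $k'(Z_1)$. If $\nu$ is nontrivial, then by (B) and a small perturbation it has log discrepancy less than $\varepsilon$ for a pair on $Z_1$ of the same kind. By induction, the algebraic closure of $k'$ in the residue field of $\nu$ has bounded degree.

Stratify the bounded family, and apply weak semistable reduction [AK00] to a log resolution over each stratum. It follows that after an extension of $k'(Z_1)$ of bounded degree, $(F,\Delta^+_F)$ has a proper log smooth model over a valuation ring extending $\nu$. The special fibre of this model has boundedly many geometric strata. (If $\nu$ is trivial, the model is simply a log resolution.)

An extension of $E$ has log discrepancy zero for $\Delta^+$, so it is a monomial valuation on this model. Its residue field is therefore purely transcendental over the function field of a stratum. This gives the bound. ∎

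**Set up 2.6.** Fix $m$. From now on, a quantity is *bounded* if it is bounded in terms of $m$ and of the types $\delta$ involved. Only finitely many types will occur, and they depend on $m$ alone.

Choose $\ell$, $2^a$ and $w(M)$ larger than all the bounded quantities below, with $M$ stably free. Then $n$ is large as well. The genus of $C$ is chosen last, in Lemma 4.4.

Write $k=\mathbb C(t)$. Fix the function field $K$ of an $m$-extension of $X(C)$. It has transcendence degree at most $n+m+1$. In Sections 3 and 4, the ground fields of varieties with a $T$-action are subfields $k'$ that are algebraically closed in $K$. If $t\in k'$, the Galois group of $k'$ surjects onto $G$, and $T_{k'}$ is a simple torus.

## 3. Torus actions on varieties of Fano type

### 3.1. Newton polytopes

In this subsection the ground field is algebraically closed.

**Lemma 3.1.** *Let $\phi$ be a Laurent polynomial on a torus $S$, with Newton polytope $Q$. If $c(Q-Q)$ contains no nonzero character, then $(S,c\operatorname{div}\phi)$ is klt.*

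*Proof.* Regard $\phi$ as a section of a nef line bundle $L$ with polytope $Q$ on a nonsingular projective toric variety $U$. Let $\mathcal J$ be the multiplier ideal of $c\operatorname{div}([q]^*\phi)$, where $[q]$ is the $q$-th power map. It is invariant under $S[q]$.

By Nadel vanishing, $\mathcal J\otimes L^{\lceil cq\rceil}\otimes H$ is globally generated, for a line bundle $H$ independent of $q$. Its sections are spanned by $S[q]$-eigenvectors. Two exponents in one eigenvector differ by $qu$, where $u$ is a character at distance $O(1/q)$ from $c(Q-Q)$. For large $q$ this forces $u=0$. So $\mathcal J$ is generated by monomials, and is trivial on $S$. Since $[q]$ is étale on $S$, the lemma follows. ∎

Let $(W,\Delta)$ be a pair with a faithful birational action of a torus $S$. Let $Y$ be a nonsingular equivariant model, and let $\Delta_Y$ be the crepant transform of $\Delta$. Denote by $D^+$ the part of $\Delta_Y$ made of the non-invariant components with positive coefficients. On the generic orbit, $D^+$ equals $\frac1j\operatorname{div}\phi$ for a Laurent polynomial $\phi$. The *Newton polytope of $\Delta$* is $\frac1j$ times that of $\phi$. Up to translation it does not depend on $Y$.

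**Proposition 3.2.** *Assume that $(W,\Delta)$ is $\delta$-lc and that $K_W+\Delta\sim_{\mathbb Q}0$. Let $Q$ be the Newton polytope of $\Delta$, and let $c=2+2/\delta$. If $c(Q-Q)$ contains no nonzero character, then $S$ acts regularly on $W$.*

*Proof.* Let $E$ be a prime divisor on $W$, so that $A_{W,\Delta}(E)\leq1$. Consider the smallest invariant closed subset of $Y$ containing the centre of $E$. It is smooth at the generic point of that centre. If it has codimension at least two, blow it up and resolve equivariantly. This decreases $A_Y(E)$, so after finitely many steps the subset is either $Y$ or an invariant prime divisor $D$.

In the first case, Lemma 3.1 on the generic orbit gives $\operatorname{ord}_ED^+\leq A_Y(E)/c$. Thus $1\geq(1-1/c)A_Y(E)$. Hence $A_Y(E)=1$, and $E$ is a divisor on $Y$.

In the second case, a multiple of $D^+$ is cut out by a section of a linearised line bundle, whose weights lie in the corresponding multiple of $Q$, up to translation. The same is then true of its restriction to $D$. Apply Lemma 3.1 to the generic orbit of $D$. By inversion of adjunction, $(Y,D+cD^+)$ is lc at the centre of $E$. If $E\neq D$, then $A_{Y,D}(E)\geq1$, and
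$$A_{W,\Delta}(E)\geq(1-1/c)A_{Y,D}(E)+\delta\operatorname{ord}_ED>1 .$$
This is impossible, so $E=D$.

After finitely many such blowups, $Y\dashrightarrow W$ is a birational contraction. So $W$ is the Proj of the section ring of a line bundle on $Y$, and $S$ acts on this ring. ∎

The last sentence also shows that a regular torus action on $W$ induces a regular action on the target of any rational contraction from $W$.

### 3.2. Weight polytopes

From now on $k'$ is as in Set up 2.6, with $t\in k'$.

**Lemma 3.3.** *Let $T'$ be a torus isogenous to $T$. No nontrivial finite subgroup of $T'$ acts faithfully on a Fano variety $F$ over $k'$ of type $\delta$ and dimension at most $m$.*

*Proof.* Such a subgroup acts faithfully on $H^0(F,-rK_F)$, which has bounded dimension. Its character group is thus generated by a Galois-stable set of bounded size, and Galois acts on it through a group of bounded order.

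On the other hand, this character group has a nonzero quotient of prime exponent $p$. If $p\neq\ell$, an element of $G$ of order $\ell$ acts nontrivially on that quotient, because $\Phi_\ell(1)=\ell$. If $p=\ell$, an element of order $2^a$ acts with order $2^a$, because one of its powers is $-1$. Both cases contradict Set up 2.6. ∎

Let a torus act faithfully on a Fano variety $B$. The *weight polytope* $P$ is the convex hull of the points $u/j$, where $u$ is a weight of $H^0(B,-jK_B)$.

For a nonzero $s\in H^0(B,-jK_B)$, write $A_s$ for the log discrepancy of the pair $(B,\frac1j\operatorname{div}s)$. It depends only on $s$ as a rational pluri-anticanonical form, and $A_B=\max_sA_s$.

Over the algebraic closure, the function field of $B$ is generated over the field of invariants by a lattice of characters $\chi^u$. The invariant valuations extending a valuation $\nu$ of the field of invariants are
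$$\nu_v\Big(\sum\phi_u\chi^u\Big)=\min_u\big(\nu(\phi_u)+\langle u,v\rangle\big).$$
When $\nu$ is trivial, I write $\operatorname{wt}_v$ for $\nu_v$. Evaluating $A_s$ on weight vectors gives
$$A_B(\operatorname{wt}_v)=\max_{u\in P}\langle-u,v\rangle.\tag{1}$$

**Proposition 3.4.** *Let $B$ be a Fano variety over $k'$ of type $\delta$ and dimension at most $n+m$, on which $T$ acts faithfully. Then there is a primitive $\rho\in N$ such that $\|\cdot\|_\rho$ is bounded on $P$.*

*Proof.* The polytope $P$ is $G$-stable, hence symmetric. It suffices to bound $|\langle u,\rho\rangle|$ on $P$ for one nonzero $\rho$.

*Step 1: the quotient.* Let $Z$ be the Proj of the invariant part of the anticanonical ring. Since $0$ is interior to $P$, the function field of $Z$ is the field of invariants, and $\dim Z\leq m$.

Fix $j$ sufficiently divisible. An invariant section has the form $s=\theta^js_Z$, where $\theta$ is the wedge of a basis of invariant vector fields and $s_Z$ is a rational section of $-jK_Z$. Moreover $A_s(\nu_v)=A_{s_Z}(\nu)$. The divisors $\operatorname{div}s_Z$ form a linear system $jB_Z+|jH|$, with $jH$ ample and free. Hence
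$$a(\nu):=A_{Z,B_Z}(\nu)=\max_{s\text{ invariant}}A_{s_Z}(\nu)\leq A_B(\nu_v).$$

I claim that equality holds for some $v$. Choose an invariant $s$ attaining the maximum, and a basis $s_i$ of weight vectors of $H^0(-jK_B)$, with weights $u_i$. Equality means that $\nu_0(s_i/s)+\langle u_i,v\rangle\geq0$ for all $i$. By Farkas' lemma, this system is solvable if every invariant monomial in the $s_i/s$ has nonnegative valuation. That holds by the choice of $s$.

The solutions form a convex set, and $a(\nu)>0$.

If an invariant prime divisor $D$ on $B_{\bar k'}$ restricts to $\mu\nu$, with $\nu$ a divisor over $Z$, then $a(\nu)\leq1/\mu$. Every prime divisor on $Z$ arises in this way, since the semistable locus surjects onto $Z$. So $B_Z$ is effective, and $(Z,B_Z)$ is a klt log Fano pair.

*Step 2: the quotient is bounded.* Suppose that $a(\nu)<\varepsilon$, with $\varepsilon$ as in Lemma 2.5. The Galois stabiliser of $\nu$ then maps onto a subgroup of bounded index in $G$. This subgroup contains an element $\gamma$ of order $2\ell$.

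Since $\Phi_{2\ell}(1)=1$, the map $1-\gamma$ is invertible on $N$. A lift of $\gamma$ acts affinely on the set of valuations $\nu_v$, and its unique fixed point is integer-valued. By averaging, this fixed point lies in the convex set of Step 1. Hence $a(\nu)\geq\delta$.

Therefore $(Z,B_Z)$ is $\delta'$-lc, with $\delta'=\min(\varepsilon,\delta)$. Work now over $\bar k'$. Let $Z'\to Z$ be a $\mathbb Q$-factorial model that extracts exactly the exceptional restrictions of invariant prime divisors $D$. It carries a $\delta'$-lc weak log Fano pair, so it is bounded by (A).

For an invariant section $s$, and $D$ restricting to $\mu\nu$, we have $\mu\leq1/\delta'$ and
$$1-\tfrac1j\operatorname{ord}_Ds=\mu\big(1-\tfrac1j\operatorname{ord}_\nu s_Z\big).$$
So $s_Z$ is effective on $Z'$. Since $Z'$ is bounded, $\frac1j\operatorname{ord}_\nu s_Z$ is bounded, and hence so is $\frac1j\operatorname{ord}_Ds$. Any weight vector divides an invariant section of twice its degree. Thus $\frac1j\operatorname{ord}_Ds$ is bounded for all weight vectors $s$.

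*Step 3: the cocharacter.* If some invariant divisor on $B$ is $\operatorname{wt}_\rho$, then (1) gives the bound.

Suppose that two invariant divisors $\mu_1\nu_{v_1}$ and $\mu_2\nu_{v_2}$ lie over the same $\nu$. Set $\rho=\mu_1\mu_2(v_1-v_2)\in N$. Evaluate both divisors on $s/s_0$, where $s$ is a weight vector and $s_0$ is invariant. Step 2 then gives the bound.

Otherwise, the invariant prime divisors $D$ correspond bijectively to the prime divisors $\nu_D$ of $Z'$. Consider the linear map
$$M\to\operatorname{Cl}(Z')_{\mathbb Q},\qquad u\mapsto\sum_D\mu_D^{-1}\operatorname{ord}_D(\chi^u)\,\nu_D .$$
Its target has bounded dimension, so it has a nonzero kernel. This produces a semi-invariant function of nonzero weight with neither zeros nor poles on $B$, which is absurd. ∎

**Corollary 3.5.** *Let $(W,\Delta)$ be of type $\delta$ over $k'$, of dimension at most $n+m$. Let $W\dashrightarrow B$ be a rational map. Assume that a Fano variety $F$ over $k'(B)$ is a model of its generic fibre, that the crepant transform of $\Delta$ on $F$ is effective, and that $T$ acts faithfully on $F$. Then $T$ acts regularly on $W$.*

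*Proof.* The transform of $\Delta$ on $F$ is anticanonical. So the Newton polytope of $\Delta$ lies in a translate of the weight polytope of $F$. Apply Propositions 3.4 and 3.2. ∎

### 3.3. Lifting the action

**Proposition 3.6.** *Let $f\colon W\to B$ be a contraction over $k'$ with $\dim W\leq n+m$. Assume that $(W,\Delta)$ is of type $\delta$, that $-K_W$ is $f$-ample, and that $B$ is a Fano variety of type $\delta'$. If $T$ acts faithfully on $B$, then it acts faithfully on $W$.*

*Proof.* Until Step 6, I work over $\bar k'$. Let $L$ be the function field of $B$, and write $L=\kappa(M)$ with $\kappa=L^T$. Let $F$ be the generic fibre of $f$, of dimension $d\leq m$, and set $V_j=H^0(F,-jK_F)$. Take $r$ and $\tau$ as in (A), such that $b=r/\tau$ is an integer and $b\geq2/\delta$.

Let $\mathcal S$ be the $G$-orbit of the cocharacter given by Proposition 3.4, and let $\|\cdot\|$ be its norm. For $\rho\in\mathcal S$, write $L=\kappa_\rho(x)$, where $\kappa_\rho$ is the field of $\rho$-invariants. The points $0$ and $\infty$ of $\mathbb P^1_{\kappa_\rho}$ are $\operatorname{wt}_{\rho}$ and $\operatorname{wt}_{-\rho}$. The other closed points are non-invariant prime divisors on $B$. Sums over closed points $p$ are weighted by degree. By (1), $A_B(0)+A_B(\infty)\leq\beta$ for a bounded $\beta$.

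*Step 1: a slope bound.* For each $p$, I choose a divisor $E_p$ over $W$ restricting to $\mu_p\operatorname{ord}_p$. For $p\neq0,\infty$, take a divisor on $W$. For $p=0,\infty$, take one with $A_W(E_p)/\mu_p\leq A_B(p)$.

To see that the latter exists, apply (B) to a general boundary that is $\mathbb Q$-linearly equivalent to $-K_W$ over $B$. Its threshold at $p$ equals that of $(W,0)$. This threshold is at most $A_B(p)$, by the Negativity Lemma and the nefness in (B).

For $s\in V_j$, set $v_p(s)=\operatorname{ord}_{E_p}(s)/\mu_p$. Apply (B) to $(1-\tau)\Delta+\frac\tau j\operatorname{div}s$, and restrict to $\mathbb P^1_{\kappa_\rho}$. This gives $\sum_p(1-\operatorname{lct}_p)\leq2$. Since $\operatorname{lct}_p\leq A_W(E_p)/\mu_p-\frac\tau jv_p(s)$, we obtain
$$\sum_pv_p(s)\leq j\beta/\tau\qquad\text{for all }0\neq s\in V_j.\tag{2}$$
The same argument for $\Delta$ itself gives
$$\sum_{p\neq0,\infty}\big(1-\operatorname{lct}_p(\Delta)\big)\leq\beta.\tag{3}$$

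The conditions $v_p\geq0$ extend any subspace of $V_j$ to a vector bundle on $\mathbb P^1_{\kappa_\rho}$. By (2) and Grothendieck's splitting theorem, *this bundle has slope at most $j\beta/\tau$.*

*Step 2: short sections.* Let $\mathcal E$ be the finite set of Galois conjugates of the chosen divisors $E_0$ and $E_\infty$, for all $\rho\in\mathcal S$. A pair $(s,u)$ with $0\neq s\in V_j$ and $u\in M_{\mathbb Q}$ is *$c$-short* if:

- $s$ has no pole along any divisor of $W$ that dominates a non-invariant divisor of $B$;
- $\operatorname{ord}_E(s)/\mu_E+\langle u,\rho\rangle\geq-c$ for every $E\in\mathcal E$ restricting to $\mu_E\operatorname{wt}_\rho$.

Shortness is preserved by Galois conjugation. It is also preserved by products, the constants being added. I claim that $V_r$ has a basis of $c$-short sections with $c$ bounded.

Fix a basis of $M$ and adjoin $q$-th roots of its characters. Let $U$ be a nonsingular projective $\mu_q^n$-equivariant model over $\kappa$ of the resulting cover of $W$. Choose it to map to $W$, to map to $\mathbb P^n$ by these roots, and to contain the divisors above $\mathcal E$. Choose it also so that the divisors below have simple normal crossings.

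For a prime divisor $E$ on $U$, let $a(E)$ be its log discrepancy for the pullback of $(W,(1+\tau)\Delta)$. Let $D$ be the pullback of the divisor of a fixed nonzero element of $V_r$. Choose invariantly numbers $e(E)\in[a(E)-1,a(E)]$ such that
$$P=D+b\sum e(E)E$$
is integral, taking $e(E)=0$ whenever possible. On divisors dominating $B$ we have $a(E)\geq1/b$, so we can take $e(E)\geq0$ there. Above the divisors in the first condition of shortness, the cover is unramified and $e(E)\leq0$.

Then $\Gamma=\sum(1-a(E)+e(E))E$ is an lc boundary, and $P\sim_{\mathbb Q}b(K_U+\Gamma)$. The sections of $P$ on the generic fibre are spanned by $V_r$.

Let $H$ be the pullback of the hyperplane at infinity. By (D), these sections are generated by the global sections of $P+b(n^2+1)H$. The eigenvectors of $\mu_q^n$ among the global sections have the form $s\chi^u$, with $s\in V_r$ and $u\in\frac1qM$. Since $e(E)\leq a(E)$, the pair $(s,u)$ is $(b\beta+O(1/q))$-short. Taking $q$ large proves the claim.

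*Step 3: linear relations.* Let $(s_\alpha,u_\alpha)$ be $c$-short pairs in $V_j$, with $c$ and $j$ bounded. Suppose that they satisfy a minimal linear relation $\sum\phi_\alpha s_\alpha=0$, with coprime coefficients $\phi_\alpha\in\kappa[M]$. I claim that
$$\phi_\alpha\in\kappa\,\chi^{m_\alpha},\quad\text{with all }\ \|(m_\alpha-u_\alpha)-(m_{\alpha'}-u_{\alpha'})\|\ \text{ bounded}.\tag{4}$$

Fix $\rho\in\mathcal S$. The $s_\alpha$ span a bundle on $\mathbb P^1_{\kappa_\rho}$ of bounded rank, whose degree is bounded above by Step 1. Trivialise its determinant over $\mathbb G_m$. By Cramer's rule, the wedges $\bigwedge_{\alpha'\neq\alpha}s_{\alpha'}$ are, up to sign, a common Laurent polynomial multiple of the $\phi_\alpha$.

Shortness bounds the orders of these wedges at $0$ and $\infty$ from below. It follows that the exponents of $x$ in $\phi_\alpha$, shifted by $-\langle u_\alpha,\rho\rangle$, lie in an interval of bounded length that does not depend on $\alpha$. This holds for all $\rho\in\mathcal S$. Since $w(M)$ is large, (4) follows.

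*Step 4: a birational action.* Let $(s,u)$ and $(s',u')$ be short pairs in $V_r$. Let $g$ be a Galois element whose image in $G$ has order the least power of $2$ exceeding $2m$. Consider the $(j+1)^{d+1}$ products
$$\prod_{i=0}^d(g^is)^{\alpha_i}(g^is')^{j-\alpha_i},\qquad0\leq\alpha_i\leq j .$$
They lie in a space of dimension $O(j^d)$, so they are dependent for some bounded $j$.

By (4), $p(g)(u-u')$ is at bounded distance from $M$, for a nonzero integer polynomial $p$ of degree at most $d$ with bounded coefficients. This polynomial is prime to the minimal polynomial of $g$. Hence $e(u-u')$ is at bounded distance from $M$, for a bounded positive integer $e$.

After increasing $c$, the basis of Step 2 therefore has the form $(s_i,u_0+u_i')$, with $u_i'\in\frac1eM$. Put $\tilde s_i=s_i\chi^{u_i'}$. Apply (4) to monomials of bounded degree in the $s_i$. A vector of $\frac1eM$ of bounded norm is zero, so the minimal relations among monomials in the $\tilde s_i$ are defined over $\kappa$.

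These relations generate the ideal of $F$. They thus define a $\kappa$-form $F_0$ of $F$, and the cover of $W$ obtained by adjoining $\frac1eM$ is birational to $T_e\times F_0$. Here $T_e$ is the torus with character lattice $\frac1eM$.

The deck group multiplies each $\tilde s_i$ by a scalar, so it commutes with the translations of $T_e$. Hence $T_e$ acts birationally on $W$, lifting the action on $B$.

*Step 5: the action is regular.* By Proposition 3.2, it suffices to bound the width of the Newton polytope of $\Delta$ along each $\rho\in\mathcal S$. The components that do not dominate $B$ contribute at most $\beta$, by (3). For the others, write $\Delta=\frac1{rj}\operatorname{div}s$ with $j$ large.

Expand elements of $V_{rj}$ in a basis of monomials in the $\tilde s_i$. Let $g_p$ be the minimum of the orders at $p$ of the coefficients. This function is additive on products, because $F_0$ is geometrically integral. The contribution to be bounded is $-\frac1{rj}\sum_pg_p(s)$.

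Set $c_0=c+\langle u_0,\rho\rangle$ and $c_\infty=c-\langle u_0,\rho\rangle$, and set $c_p=0$ for all other $p$. By shortness,
$$\epsilon_p:=v_p-g_p+jc_p\geq0\quad\text{on }V_{rj},$$
and $\epsilon_p$ is additive on products.

Compare two bundles with generic fibre $V_{2rj}$. The first is the bundle of Step 1, which has slope at most $2rj\beta/\tau$. The second is its subsheaf defined by the conditions $g_p\geq2jc_p$, which has slope at least $-4jc-2$.

On the subspace $sV_{rj}$ we have $\epsilon_p\geq\epsilon_p(s)$. So the quotient of the two bundles has length at least $\lfloor\epsilon_p(s)\rfloor\dim V_{rj}$ at $p$. For large $j$ we have $\dim V_{2rj}\leq2^{d+1}\dim V_{rj}$. It follows that $\frac1j\sum_p\lfloor\epsilon_p(s)\rfloor$ is bounded.

Finally, $v_p(s)\geq0$ for all $p$, and $g_p(s)$ is an integer for $p\neq0,\infty$. Hence
$$-\sum_pg_p(s)\leq\sum_p\lfloor\epsilon_p(s)\rfloor+2,$$
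which gives the required bound.

*Step 6: descent.* The pairs in $\operatorname{Aut}(W)\times T$ that commute with $f$ form a linear algebraic group over $k'$. By Step 5 it surjects onto $T$. A maximal torus of this group contains a $k'$-torus $T'$ that maps onto $T$ with finite kernel. The kernel acts faithfully on the generic fibre of $f$, so it is trivial by Lemma 3.3. ∎

## 4. Tori in the Sarkisov Program

### 4.1. Mori towers

**Definition 4.1.** Let $K''\subset K'$ be subfields that are algebraically closed in $K$, with $K'/K''$ rationally connected. A *Mori tower* of $K'/K''$ is a chain
$$K'=K_0\supset K_1\supset\dots\supset K_r=K'',$$
together with terminal $\mathbb Q$-factorial Fano varieties $F_i$ of Picard rank one over $K_{i+1}$, with function field $K_i$. The step $F_i$ *carries $T$* if $t\in K_{i+1}$ and $T$ acts faithfully on $F_i$. The tower *carries $T$* if one of its steps does.

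Towers exist by the MMP, and they can be concatenated. The top step of a tower over $\mathbb C$ is the generic fibre of a Mori fibre space: spread it out, terminalise, and run the MMP over the base.

**Lemma 4.2.** *Assume that $t\in K''$ and that $T$ acts faithfully and birationally on $K'/K''$. Then some Mori tower of $K'/K''$ carries $T$.*

*Proof.* Take a nonsingular equivariant model and run the MMP. This gives an equivariant Mori fibre space $Y\to B$. Since $T$ is simple, the kernel of its action on $B$ is either $T$ or finite.

In the first case, the generic fibre carries $T$. In the second case, the generic fibre has dimension at most $m$, so the kernel is trivial by Lemma 3.3. We then conclude by induction on the dimension. ∎

**Lemma 4.3.** *Let $F$ be a step that carries $T$. Then $T$ embeds in the connected centre of the reductive quotient of $\operatorname{Aut}^0(F)$.*

*Proof.* Geometrically, choose a maximal torus containing $T$, and a Levi subgroup containing that torus. Let $\alpha$ be a root of the Levi subgroup.

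We have $A_F(\operatorname{wt}_{\alpha^\vee})\geq1$. By (1), some $H^0(-jK_F)$ has a weight $u$ with $|\langle u,\alpha^\vee\rangle|\geq j$. The reflection of $u$ in $\alpha$ is also a weight. By Proposition 3.4, $\alpha|_T$ therefore has bounded norm, and so is zero. ∎

**Lemma 4.4.** *Assume that the genus of $C$ is large in terms of $n$, $m$, $|G|$ and $\delta$. Let $Y\to B$ be a Mori fibre space over $k'$, with $Y$ of type $\delta$, whose generic fibre carries $T$. Then $t\in k'$.*

*Proof.* In this proof, constants may also depend on $n$ and $|G|$. Work over $\bar k'$. By (A) and (C), $B$ is bounded. Add to the boundary of $Y$ one half of the pullback of a general very ample divisor of bounded degree on $B$. Then [Bir24, Theorem 1.3] shows that the morphisms $Y\to B$ form a bounded family.

By Noetherian induction on this family, there is a dense open subset $U\subset B$, itself in a bounded family, over which the connected centres of Lemma 4.3 form a torus. The splitting field of $T$ is thus unramified over $U$. It defines a cover of $U$ of degree at most $|G|$, whose first Betti number is bounded.

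If $t$ were nonconstant on $B$, this cover would dominate $C$, which is impossible when the genus of $C$ is large. So $t$ is algebraic over $k'$, and hence lies in $k'$. ∎

Set $\delta_0=1/2$. Let $\delta_{i+1}\leq\delta_i$ be given by (C), for type $\delta_i$ and relative dimension at most $m$. Only $\delta_0,\dots,\delta_{m+1}$ are used. This fixes the constants of Set up 2.6, and then the genus bound $g_0$.

**Proposition 4.5.** *Let $W$ be of type $\delta_i$ over $k'$, with function field algebraically closed in $K$ and of transcendence degree at most $n+m+1-i$ over $\mathbb C$. Let $Y\to B$ be a Mori fibre space, where $Y$ is a birational contraction of a terminalisation of $W$. Assume that either*

1. *the generic fibre of $Y\to B$ carries $T$, or*
2. *every Mori tower of $k'(B)/k'$ carries $T$.*

*Then $t\in k'$, and $T$ acts faithfully on $W$.*

*Proof.* I use descending induction on $i$. For $i>m$, neither hypothesis can hold, for dimension reasons. In case 1, apply Lemma 4.4 and Corollary 3.5.

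In case 2, the fibres have dimension at most $m$, so $B$ is of type $\delta_{i+1}$. Run the MMP on a terminalisation of $B$. The resulting Mori fibre space satisfies 1 or 2. By induction, $t\in k'$ and $T$ acts faithfully on $B$. It then acts faithfully on the anticanonical model $B^+$ of $B$.

Since $Y$ is a Mori dream space, a small modification of $Y$ maps to $B^+$. Let $W^+$ be its relative anticanonical model over $B^+$. By Proposition 3.6, $T$ acts faithfully on $W^+$, and hence on the anticanonical model of $W^+$. The crepant transform of the boundary of $W$ on this model is effective, so Corollary 3.5 applies. ∎

### 4.2. General case

**Theorem 4.6.** *Let $K'\supset\mathbb C$ be algebraically closed in $K$. If one Mori tower of $K'/\mathbb C$ carries $T$, then every one does.*

*Proof.* I use induction on the transcendence degree of $K'$. Call a Mori fibre space $Y/B$ with function field $K'$ *good* if its generic fibre carries $T$, or if some tower of $\mathbb C(B)/\mathbb C$ does. By induction, every tower whose top step comes from a good $Y/B$ carries $T$. By Theorem 1.1, it is enough to show that links preserve goodness.

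Consider a link from a good $Y_1/B_1$ to $Y_2/B_2$, and let $W\to R$ be as in (E). Put $k'=\mathbb C(R)$. If some tower of $k'/\mathbb C$ carries $T$, then $Y_2/B_2$ is good, by concatenation.

Assume that no tower of $k'/\mathbb C$ carries $T$. Then either the generic fibre of $Y_1/B_1$ carries $T$, or, by induction, every tower of $\mathbb C(B_1)/k'$ does. Proposition 4.5 applies to the generic fibre of $W\to R$. Thus $t\in k'$, and $T$ acts faithfully on this generic fibre. Hence it acts compatibly on the generic fibres of $Y_2$ and $B_2$ over $R$.

If the action on the latter is trivial, the generic fibre of $Y_2/B_2$ carries $T$. Otherwise that action is faithful, by Lemma 3.3, and Lemma 4.2 gives a tower of $\mathbb C(B_2)/k'$ that carries $T$. In both cases $Y_2/B_2$ is good. ∎

*Proof of Theorem 1.4.* By Lemma 4.2, some tower of $k(T)/k$ carries $T$. Concatenate it with towers of $K/k(T)$ and of $k/\mathbb C$, and apply Theorem 4.6. ∎

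*Proof of Theorem 1.3.* Part 1 is Lemma 2.3, since $k$ is rational over $\mathbb C$.

For part 3, a Fano variety with canonical singularities is of type $1/2$. If its function field were $K$, then Theorem 1.4 and Proposition 4.5 with $k'=\mathbb C$ would give $t\in\mathbb C$, a contradiction.

For part 2, identify the two function fields with $K$. It then contains two subfields $k_1,k_2$, with tori $T_1,T_2$ over them. Fix a Mori tower of $K/\mathbb C$. By Theorem 1.4, one step carries $T_1$ and one step carries $T_2$. Both have dimension at least $n$, and $2n>n+m+1$. So they are the same step $F$, defined over a field $K'$ that contains $k_1$ and $k_2$.

By Lemma 4.3, both tori embed in one torus over $K'$ of dimension at most $\dim F<2n$. Their images meet in positive dimension. Since both are simple, the images coincide. Hence $T_1\simeq T_2$ over $K'$, and the two tori have the same splitting field
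$$L=K'\cdot\mathbb C(C_1)=K'\cdot\mathbb C(C_2).$$

The extension $K'/k_i$ is rationally connected, and therefore so is $L/\mathbb C(C_i)$. As $C_i$ has positive genus, $\mathbb C(C_i)$ is the function field of the maximal rationally connected quotient of $L$. So $\mathbb C(C_1)=\mathbb C(C_2)$ inside $L$. Taking invariants under $\operatorname{Gal}(L/K')$ gives $k_1=k_2$.

The character lattices of $T_1$ and $T_2$ are isomorphic as modules over this Galois group. Hence $T_1\simeq T_2$ over $k_1$, and $X(C_1)$ is birational to $X(C_2)$. ∎

*Proof of Corollary 1.5.* Apply Theorem 1.3 with $m+\dim Y+1$ in place of $m$. By the Riemann existence theorem, there are continuum many pairwise non-isomorphic curves $C_i$ of genus at least $g_0$ that are $G$-covers of $\mathbb P^1$. Take $Y_i=X(C_i)\times Y$. ∎

**Remark 4.7.** Replacing $X(C)$ by $X(C)\times\mathbb P^j$ lowers the number of variables needed for rationality by exactly $j$, until it reaches zero. So every nonnegative integer is the least $m$ such that $X\times\mathbb P^m$ is rational, for some complex variety $X$.
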